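\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\undim}{\underline{dim}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ER}{\exists\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\title{Universality of linear stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that deciding whether the modules of a maximal green sequence are the stable modules of a central charge is complete for the existential theory of the reals. This holds already for linearly oriented quivers of type $A$. Every finite simplicial complex is a retract of a chamber of central charges for such a quiver. For general algebras, the linearity problem is at least as hard even when restricted to the longest maximal green sequences.

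In type $A$ the stable modules form the visibility graph of a terrain. As a consequence, recognizing visibility graphs of terrains and of simple polygons is also complete for the existential theory of the reals.
\end{abstract}

\maketitle

Stability of quiver representations goes back to King \cite{King}, and central charges on triangulated categories to Bridgeland \cite{B}. By work of Reineke \cite{R}, a generic central charge for a Dynkin quiver factors the Donaldson--Thomas invariant into quantum dilogarithms, one for each stable module. Keller \cite{Keller} obtained such a factorization from every maximal green sequence. Igusa \cite{I} proved that, for hereditary algebras, maximal green sequences are exactly the finite green \emph{nonlinear} stability conditions. The problem behind that paper is to say which of them are linear. More precisely, it asks which sets of modules occurring in maximal green sequences, and especially in the longest ones, are the sets of stable modules of a central charge.

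There are positive answers for the longest sequences in type $A$ \cite{AI}, \cite{Kinser}, for one orientation of each Dynkin diagram \cite{Q}, and for some longest sequence in each affine type $A$ \cite{AI}. Nonlinear sequences appear in \cite{AI} and \cite{LQ}, and Li and Liu \cite{LL} give a numerical criterion for linearity. We show that the general problem is exactly as hard as deciding whether a system of polynomial equations has a real solution. This is so for the simplest family of quivers.

We use the conventions of \cite{I}. Let $\Lambda$ be a finite dimensional algebra over a field $K$ with $n$ simple modules. A \emph{linear stability function}, or central charge, is given by $a\in\RR^n$ and $b\in(0,\infty)^n$. It assigns to each module $M\ne0$ the slope
\[
\mu(M)=\frac{a\cdot\undim M}{b\cdot\undim M}.
\]
The module $M$ is \emph{stable}, resp.\ \emph{semistable}, if every nonzero proper submodule has slope $>\mu(M)$, resp.\ $\ge\mu(M)$. A set $\cS$ of modules is \emph{linear} if it is the set of stable modules for some $(a,b)$. The \emph{chamber} of $\cS$ is the set of those $(a,b)$ for which the stable modules and the semistable indecomposable modules are both exactly the members of $\cS$.

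A \emph{maximal green sequence} is a sequence of Schurian modules $M_1,\dots,M_m$ with $\Hom(M_i,M_j)=0$ for $i<j$, into which no further nonzero module can be inserted. By \cite[Theorem 3.8]{I} this is the same as a finite Harder--Narasimhan (HN) system. That is, every module has a unique filtration whose $i$th subquotient is an iterated self-extension of $M_i$. For hereditary algebras it agrees with the definition by quiver mutation \cite[Theorem C]{I}.

Let $\Lambda_n$ be the path algebra of $1\to2\to\cdots\to n$. Recall that $\ER$ is the class of problems which reduce in polynomial time to the real solvability of a system of integer polynomial equations and inequalities. It contains NP and is contained in PSPACE \cite{SCM}.

\begin{customthm}{A}\label{thmA}
It is $\ER$-complete to decide, given $n$ and a maximal green sequence for $\Lambda_n$, whether its set of modules is linear.
\end{customthm}

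In particular the problem is NP-hard. Unless $\mathrm{NP}=\ER$, linearity cannot even be certified by data which can be checked in polynomial time. The construction also has unconditional consequences.

\begin{customthm}{B}\label{thmB}
\begin{enumerate}
\item[(a)] Every finite simplicial complex is homeomorphic to a retract of the chamber of some maximal green sequence for some $\Lambda_n$. So these chambers can have any number of components and any finite abelian group in their homology.
\item[(b)] There is $c>0$ such that, for infinitely many $n$, some maximal green sequence for $\Lambda_n$ has a linear set of modules, but every integral $(a,b)$ with this set of stable modules has an entry larger than $2^{2^{cn}}$.
\end{enumerate}
\end{customthm}

The longest sequences for $\Lambda_n$ contain all indecomposable modules, and that set is linear. For other algebras the restriction to longest sequences does not help.

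\begin{customthm}{C}\label{thmC}
Over an infinite field, it is $\ER$-hard to decide whether a given finite dimensional algebra has a maximal green sequence whose set of modules is linear. This remains true for algebras which have maximal green sequences, all of them consisting of the same modules.
\end{customthm}

A central charge for $\Lambda_n$ is an $x$-monotone polygonal path, or \emph{terrain}. The stable modules are the pairs of its vertices which see each other above it. So the linearity problem contains a recognition problem from computational geometry, and our proof settles that problem too.

\begin{customthm}{D}\label{thmD}
It is $\ER$-complete to decide whether a given graph is the visibility graph of a simple polygon. The same holds for visibility graphs of terrains. Both statements remain true if the order of the vertices along the boundary is prescribed.
\end{customthm}

The complexity of recognizing visibility graphs of simple polygons is a question from the 1980s; see \cite{GG} and \cite[Problem 17]{TOPP}. Everett \cite{E} placed the problem in PSPACE. To our knowledge it was not known to be NP-hard, for polygons or for terrains. Completeness for $\ER$ was known for visibility graphs of point sets \cite{CH} and of polygons with holes \cite{BOZ}.

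The natural combinatorial candidates for terrain visibility graphs are the \emph{persistent} graphs \cite{AEK}, \cite{ES}. They correspond to triangulations of three-dimensional cyclic polytopes \cite{FR}, as do equivalence classes of maximal green sequences for $\Lambda_n$ \cite{W}. The work closest to ours is that of Ameer, Gibson-Lopez, Krohn, Soderman and Wang \cite{Ameer}, who found a persistent graph on $35$ vertices which is not the visibility graph of a terrain. Two ideas used below come from their paper. A graph on seven vertices can impose an inequality on the abscissae of a terrain, and interleaving such configurations makes the inequalities interact. What is new here is a pair of gadgets which impose arbitrarily many such inequalities and nothing more. The last step is a monotone arithmetic encoding in the tradition of Mn\"ev \cite{Mnev} and Shor \cite{Shor}.

\vskip.2cm
Contents of the paper:
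\vskip.2cm

Section \ref{sec1}. We translate central charges for $\Lambda_n$ into terrains. We also give a condition on a graph which guarantees that it comes from a maximal green sequence.

Section \ref{sec2}. We attach to three points on a line the ratio $r(T)$ of their two gaps. A graph on ten vertices forces $r(A)r(T)<1$ for two of its triples, and this bound is sharp. An operation which joins two graphs transmits inequalities between ratios from left to right.

Section \ref{sec3}. We express any system of strict polynomial inequalities through ratios, and prove Theorems \ref{thmA} and \ref{thmB}.

Section \ref{sec4} proves Theorem \ref{thmC}, and Section \ref{sec5} proves Theorem \ref{thmD}.

\section{Linear stability functions and terrains}\label{sec1}

\subsection{Stable modules as visible chords}

For $0\le i<j\le n$ let $M_{ij}$ be the indecomposable $\Lambda_n$-module with support $\{i+1,\dots,j\}$. These are all the indecomposable modules, and they are Schurian. The nonzero proper submodules of $M_{ij}$ are the $M_{kj}$ with $i<k<j$, and $M_{ij}/M_{kj}=M_{ik}$. Therefore
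\begin{equation}\label{eq:hom}
\Hom(M_{kl},M_{ij})\ne0\quad\Longleftrightarrow\quad i\le k<j\le l.
\end{equation}

Until Section \ref{sec5}, a \emph{graph} has a finite linearly ordered vertex set in which consecutive vertices are adjacent. The notation $ij$ for a pair of vertices includes the assumption $i<j$. For a graph $G$ on $\{0,\dots,n\}$ put
\[
\cS(G)=\{M_{ij}\,:\,ij\text{ is an edge of }G\}.
\]

\begin{defn}
A \emph{terrain} is a sequence of points $p_i=(x_i,y_i)$ with strictly increasing abscissae. Two of its points $p_i,p_j$ \emph{see each other} if every $p_k$ with $i<k<j$ lies strictly below the segment $p_ip_j$. Such pairs are the edges of the \emph{visibility graph}. The pair $ij$ is \emph{blocked} by $k$ if $i<k<j$ and $p_k$ lies strictly above that segment. A \emph{realization} of $G$ is a terrain with visibility graph $G$ in which every non-edge is blocked.
\end{defn}

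Being a realization is an open condition. It is preserved by the maps
\[
(x,y)\mapsto(cx+c',\ dy+d'x+d''),\qquad c,d>0,
\]
which we call \emph{admissible}. The following dictionary is standard; compare the chord diagrams of \cite{AI}.

\begin{prop}\label{prop:dict}
The chamber of $\cS(G)$ is homeomorphic to the space of realizations of $G$ with $p_0=0$. The set $\cS(G)$ is linear if and only if $G$ is the visibility graph of a terrain, and this holds if and only if $G$ has a realization.
\end{prop}

\begin{proof}
Given $(a,b)$, put $p_0=0$ and $p_k=p_{k-1}+(b_k,a_k)$. Then $\mu(M_{ij})$ is the slope of $p_ip_j$. We have $\mu(M_{kj})>\mu(M_{ij})$ exactly when $p_k$ is strictly below this segment. So $M_{ij}$ is stable if and only if $p_i,p_j$ see each other. It is semistable if and only if $ij$ is not blocked.

It remains to turn a terrain into a realization of its visibility graph. Replace each $y_k$ by $y_k-\eps x_k^2$. This raises $p_k$ relative to $p_ip_j$ by $\eps(x_k-x_i)(x_j-x_k)$. For small $\eps>0$ all edges survive and all non-edges become blocked.
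\end{proof}

\subsection{Slope orders}

\begin{defn}
A \emph{slope order} on a graph $G$ is a real function $s$ on its edges with the following properties, whenever the pairs to which $s$ is applied are edges.
\begin{enumerate}
\item[(S1)] $s(ij)<s(ik)$ and $s(ik)<s(jk)$ for $i<j<k$.
\item[(S2)] If $ij$ and $jk$ are edges, then $s(ij)<s(jk)$ when $ik$ is an edge, and $s(ij)>s(jk)$ when it is not.
\end{enumerate}
\end{defn}

We will often use the following observation. Suppose that, in a terrain, $p_j$ sees both $p_i$ and $p_k$, where $i<j<k$. If $p_ip_j$ has smaller slope than $p_jp_k$, then both segments lie below $p_ip_k$, so $p_i$ sees $p_k$. If the slopes are equal, then $ik$ is neither an edge nor blocked. If the first slope is larger, then $j$ blocks $ik$. Hence (S2) holds for the slopes in a realization. Condition (S1) holds by the definition of visibility. This proves:

\begin{lem}\label{lem:slopes}
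The slopes of the edges in a realization of $G$ form a slope order.\qed
\end{lem}

An \emph{arch} is an induced path in $G$ whose vertices are increasing. Any two vertices are joined by an arch, for example by a shortest increasing path. By (S2), a slope order strictly decreases along an arch. A \emph{cap} is an increasing triple of vertices which lie on a common arch. In every realization, the middle point of a cap lies strictly above the segment joining the other two.

\begin{prop}\label{prop:mgs}
If $s$ is a slope order on $G$, then $\cS(G)$, listed in increasing order of $s$, is a maximal green sequence for $\Lambda_n$. Ties may be broken arbitrarily.
\end{prop}

\begin{proof}
Let $ij\ne kl$ be edges with $i\le k<j\le l$. By \eqref{eq:hom} we must show that $s(ij)<s(kl)$. If $i=k$ or $j=l$, this is (S1). Otherwise let $e$ and $e'$ be the first and last edges of an arch from $k$ to $j$. Then
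\[
s(ij)<s(e')\le s(e)<s(kl).
\]

If a nonzero module can be inserted into the sequence, then so can an indecomposable module $M_{ik}$, where $ik$ is a non-edge. Let $e,e'$ be the first and last edges of an arch from $i$ to $k$. Then $s(e')<s(e)$. But $M_{e'}$ is a submodule and $M_e$ is a quotient of $M_{ik}$. So $M_{ik}$ would have to come before $M_{e'}$ and after $M_e$, which is impossible.
\end{proof}

The inequalities (S1), (S2) depend only on $G$. So a slope order, if there is one, can be found in polynomial time by topological sorting.

\begin{rem}
Fix the abscissae, as one does for the classical slope functions of \cite[Remark 1.2]{I}. Then the realizations of $G$ form a convex polyhedral cone, since each non-edge must be blocked by the inner vertices of any arch joining its ends. In that setting linearity is a linear programming problem. So the phenomena in Theorems \ref{thmA} and \ref{thmB} are due to the freedom in the choice of $b$.
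\end{rem}

\section{Inequalities imposed by a graph}\label{sec2}

For an increasing triple $T=(t_1,t_2,t_3)$ of real numbers put
\[
r(T)=\frac{t_3-t_2}{t_2-t_1}.
\]
In formulas concerning a realization, a vertex stands for its abscissa. Admissible maps do not change $r(T)$.

\subsection{Wires}

\begin{defn}
A \emph{wire} $(A,v,C)$ in a graph consists of vertices
\[
a_1<a_2<a_3<v<c_1<c_2<c_3
\]
with the following properties. The triples $A=(a_1,a_2,a_3)$ and $C=(c_1,c_2,c_3)$ are caps. The vertex $v$ is adjacent to the other six. The pairs $a_1c_1$ and $a_3c_3$ are edges, and $a_2c_2$ is not.
\end{defn}

For seven abscissae in this order put
\[
\rho_A=r(A)\,\frac{v-a_1}{v-a_3}>r(A),\qquad
\rho_C=r(C)\,\frac{c_1-v}{c_3-v}<r(C).
\]
Let $W$ be the graph on these seven vertices in which $v$ is adjacent to all the others and the remaining edges are
\[
a_1a_2,\ a_2a_3,\ c_1c_2,\ c_2c_3,\ a_1c_1,\ a_1c_2,\ a_1c_3,\ a_2c_3,\ a_3c_3.
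\]
Then $W$ is a wire. Part (a) of the next lemma is an inequality of the kind found in \cite{Ameer}.

\begin{lem}\label{lem:wire}
\begin{enumerate}
\item[(a)] Every wire in a realization of a graph satisfies $\rho_A<\rho_C$. In particular $r(A)<r(C)$.
\item[(b)] Any seven abscissae with $\rho_A<\rho_C$ are those of a realization of $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Place the point $v$ at the origin. Let $\sigma_i$ and $\tau_i$ be the slopes of the lines joining it to $a_i$ and $c_i$. Suppose that the triples $\sigma$ and $\tau$ are increasing.

The map $(x,y)\mapsto(w,z)=(-1/x,\,y/x)$ takes the line $y=\alpha x+\beta$ to the line $z=\alpha-\beta w$. It preserves ``above'' and ``below'' where $x>0$ and exchanges them where $x<0$. On either side, $w$ increases with $x$, and three points satisfy $r(w)=r(x)\,x_1/x_3$. Consequently
\begin{equation}\label{eq:caps}
\begin{aligned}
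a_2\text{ lies strictly above }a_1a_3&\iff r(\sigma)>\rho_A,\\
c_2\text{ lies strictly above }c_1c_3&\iff r(\tau)<\rho_C.
\end{aligned}
\end{equation}

(a) By Lemma \ref{lem:slopes} we have
\begin{equation}\label{eq:order}
\sigma_1<\tau_1<\tau_2<\sigma_2<\sigma_3<\tau_3.
\end{equation}
Hence $r(\sigma)<r(\tau)$, and \eqref{eq:caps} gives $\rho_A<\rho_C$.

(b) Put $\rho=(\rho_A+\rho_C)/2$. For small $\eta>0$ take
\[
\sigma=(0,1,1+\rho),\qquad \tau=(\eta,\,1-\eta,\,1+\rho+\eta).
\]
These slopes determine the ordinates. They satisfy \eqref{eq:order} and both conditions in \eqref{eq:caps}. So $v$ sees all six points, and $a_1a_3$ and $c_1c_3$ are blocked. The pair $a_ic_j$ is an edge if $\sigma_i<\tau_j$, and is blocked by $v$ otherwise. This is a realization of $W$.
\end{proof}

\subsection{Inverting a ratio}

Wires only say that ratios grow from left to right, and such conditions can always be met. The next graph gives an upper bound.

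\begin{defn}
The graph $H$ has the ten vertices
\[
t_1<a_1<a_2<a_3<v<c_1<t_2<t_3<c_2<c_3.
\]
Its edges are those of $W$, the seven edges from $t_1$ to the vertices of $W$, and
\[
t_1t_2,\quad t_2t_3,\quad c_1t_2,\quad t_2c_2,\quad t_3c_2.
\]
\end{defn}

Both $A=(a_1,a_2,a_3)$ and $T=(t_1,t_2,t_3)$ are caps of $H$.

\begin{lem}\label{lem:hub}
Let $\alpha,\beta>0$. There is a realization of $H$ with $r(A)=\alpha$ and $r(T)=\beta$ if and only if $\alpha\beta<1$.
\end{lem}

\begin{proof}
In any realization, Lemma \ref{lem:wire}(a) and the order of the vertices give
\[
r(A)<\rho_C=\frac{c_1-v}{c_2-c_1}\cdot\frac{c_3-c_2}{c_3-v}
<\frac{c_1-v}{c_2-c_1}<\frac{t_2-t_1}{t_3-t_2}=\frac1{r(T)}.
\]

Conversely, let $\alpha\beta<1$. For small $\delta>0$ take the abscissae
\begin{gather*}
T=(0,\,1,\,1+\beta),\qquad A=(\delta,\ \delta+\delta^2,\ \delta+(1+\alpha)\delta^2),\\
v=2\delta,\qquad C=(1-\delta,\ 1+\beta+\delta,\ 1/\delta).
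\end{gather*}
They are in the right order, and $r(A)=\alpha$, $r(T)=\beta$. As $\delta\to0$ we have $\rho_A\to\alpha$ and $\rho_C\to1/\beta$. Fix $\delta$ so that $\rho_A<\rho_C$. Lemma \ref{lem:wire}(b) gives a realization of $W$ with these abscissae.

Put $x_0=1-\delta/2$, which lies between $c_1$ and $t_2$. For small $\eta>0$, move the realization of $W$ by the admissible map
\[
(x,y)\mapsto(x,\ x-x_0+\eta y).
\]
Give $t_1,t_2,t_3$ the ordinates $0,\eta,0$. In the limit $\eta=0$, the points of $W$ lie on the line $\ell:y=x-x_0$ and those of $T$ lie on the $x$-axis. The point $t_1$ is strictly above $\ell$, and $t_2,t_3$ are strictly below it. The points $a_1,a_2,a_3,v,c_1$ are strictly below the axis, and $c_2,c_3$ are strictly above it. We read off the following for small $\eta>0$.
\begin{itemize}
\item The points $t_2,t_3$ do not affect visibility within $W$.
\item The pairs $t_1t_2$ and $t_2t_3$ are edges, and $t_2$ blocks $t_1t_3$.
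\item The point $t_1$ sees every point of $W$, since in the limit the open segment joining them is strictly above $\ell$.
\item A pair consisting of $t_2$ or $t_3$ and a point of $W$ is blocked by any point of $W$ between them. The pairs with no such point are $c_1t_2$, $t_2c_2$, $t_3c_2$, which are edges, and $c_1t_3$, which is blocked by $t_2$.
\end{itemize}
So we have a realization of $H$.
\end{proof}

Let $H^*$ be $H$ with the order of its vertices reversed, and let $A^*,T^*$ be the corresponding caps. The reflection $x\mapsto-x$ inverts every ratio. So the pairs $(r(A^*),r(T^*))$ which occur in realizations of $H^*$ are exactly the positive pairs with product $>1$.

\subsection{Joining two graphs}

\begin{defn}\label{def:join}
Let $L$ and $R$ be graphs. A \emph{link} is a pair $(T,T')$ consisting of a cap $T=(t_1,t_2,t_3)$ of $L$ and a cap $T'=(t_1',t_2',t_3')$ of $R$. The \emph{join} of $L$ and $R$ along two links has the vertices
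\[
L<u^1<B^1<v^1<u^2<B^2<v^2<R.
\]
Here $u^j$, $v^j$ and the triple $B^j$ are new vertices belonging to the $j$th link. We write $(T,T')$, $u$, $v$ and $B=(b_1,b_2,b_3)$ for the data of either link. The edges are:
\begin{enumerate}
\item[(J1)] the edges of $L$ and of $R$, and $b_1b_2$, $b_2b_3$;
\item[(J2)] all pairs of vertices from two different sets among $L,\{u^1\},\{v^1\},\{u^2\},\{v^2\},R$;
\item[(J3)] $ub_i$ and $b_iv$ for $i=1,2,3$;
\item[(J4)] $pb_i$ for $p\in L$, where $p\le t_i$ if $i=1,3$, and $p<t_2$ if $i=2$;
\item[(J5)] $b_iq$ for $q\in R$, where $q\ge t_i'$ if $i=1,3$, and $q>t_2'$ if $i=2$.
\end{enumerate}
\end{defn}

Caps of $L$ and $R$ remain caps of the join. A realization of the join restricts to realizations of $L$ and $R$, since their vertex sets are intervals.

\begin{prop}\label{prop:join}
\begin{enumerate}
\item[(a)] In every realization of the join, $r(T)<r(T')$ for both links.
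\item[(b)] Suppose given realizations of $L$ and $R$ with $r(T)<r(T')$ for both links. Then the join has a realization which contains their images under admissible maps.
\item[(c)] If $L$ and $R$ have slope orders, so does the join.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Both $(T,u,B)$ and $(B,v,T')$ are wires. So $r(T)<r(B)<r(T')$.

For (b) and (c) we first carry out a construction starting from \emph{arbitrary} terrains indexed by the vertices of $L$ and $R$. Put $q_h=(h,h^2)$ for $h=0,\dots,5$. The segment $q_hq_l$ has slope $h+l$. Place $u^1,v^1,u^2,v^2$ at $q_1,q_2,q_3,q_4$. For small $\eps>0$, move the terrains of $L$ and $R$ by the admissible maps
\[
(x,y)\mapsto(\eps x,\ \eps^2y),\qquad
(x,y)\mapsto(5+\eps x,\ 25+10\eps x+\eps^2y)
\]
respectively. As $\eps\to0$ they shrink to $q_0$ and $q_5$. Slopes between points of $L$ tend to $0$, and slopes between points of $R$ tend to $10$.

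Fix a link. Then $u=q_k$ and $v=q_{k+1}$ with $k=1$ or $3$. Let $\sigma(p)$ be the slope from $p\in L$ to $u$, and let $\tau(q)$ be the slope from $v$ to $q\in R$. In terms of the original abscissae $x_p$ and $x_q$,
\begin{equation}\label{eq:expansion}
\sigma(p)=k+\eps x_p+O(\eps^2),\qquad \tau(q)=k+6+\eps x_q+O(\eps^2).
\end{equation}
With $(e_1,e_2,e_3)=(1,-1,1)$ put
\[
\lambda_i=\sigma(t_i)+e_i\eps^2,\qquad \nu_i=\tau(t_i')-e_i\eps^2.
\]
Both triples are increasing for small $\eps$. Place $b_i$ where the line through $u$ of slope $\lambda_i$ meets the line through $v$ of slope $\nu_i$. As $\eps\to0$, the $b_i$ tend to the intersection point of the lines $q_0u$ and $vq_5$. This point has abscissa $5(k+1)/6\in(k,k+1)$ and lies strictly below the segment $uv$.

The intersection point is a smooth function of the two slopes $(\lambda,\nu)$. If its abscissa is $x$, its partial derivatives with respect to $\lambda$ and $\nu$ are
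\[
\frac{x-k}{\nu-\lambda}\,(1,\nu)\qquad\text{and}\qquad\frac{k+1-x}{\nu-\lambda}\,(1,\lambda).
\]
Let $g_1,g_2$ and $g_1',g_2'$ be the gaps of $T$ and $T'$ in the original terrains. By \eqref{eq:expansion} there are constants $c,c'>0$ with
\begin{equation}\label{eq:b}
b_{i+1}-b_i=\eps\bigl(c\,g_i\,(1,k+6)+c'g_i'\,(1,k)\bigr)+O(\eps^2),\qquad i=1,2.
\end{equation}
In particular all abscissae are in the right order. Call $L$, $R$, $B^1$, $B^2$ the \emph{blocks}.
\vskip.2cm

\underline{Claim}: Let $\eps$ be small, and consider two vertices which do not lie in a common block. They see each other if they are adjacent in the join. Otherwise the pair is blocked.
\vskip.2cm

Proof: For a pair in (J2), the segment tends to some $q_hq_l$. All intermediate points $q_m$, and the limit points of any intermediate $B^j$, lie strictly below it. Its slope tends to a value in $[1,9]$, so the intermediate points of $L$ and $R$ lie below it as well. The pairs in (J3) see each other because $\lambda$ and $\nu$ are increasing.

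Next consider a pair $zb_i$ with $z<u$. It is blocked by $u$ if the slope of $zu$ exceeds $\lambda_i$. If $z\notin L$, then the limit of $z$ is strictly below the line $q_0u$. So the slope of $zu$ tends to a value $>k$, and the pair is blocked. If $z\in L$, then $u$ sees both $z$ and $b_i$. So they see each other if $\sigma(z)<\lambda_i$, and are blocked by $u$ if $\sigma(z)>\lambda_i$. By \eqref{eq:expansion} this is exactly the rule (J4).

Pairs $b_iz$ with $z>v$ are treated in the same way. If $z\notin R$, its limit is strictly below the line $vq_5$, and $v$ blocks the pair. If $z\in R$, comparing $\nu_i$ with $\tau(z)$ gives (J5). This proves the Claim.
\vskip.2cm

(b) Apply the construction to the given realizations. By the Claim, it only remains to show that $b_2$ blocks $b_1b_3$. By \eqref{eq:b}, the limiting slope of $b_ib_{i+1}$ is a strictly increasing function of $g_i/g_i'$. The hypothesis $r(T)<r(T')$ says that $g_2/g_2'<g_1/g_1'$. So the slope decreases at $b_2$, as required.

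(c) Apply the construction to any terrains. If an edge of the join is not inside a block, let $s$ be its slope. On the edges of $L$ and $R$ use the given slope orders, rescaled to take values in $(-\frac12,\frac12)$ and $(\frac{19}2,\frac{21}2)$ respectively. Finally put $s(b_1b_2)=k+4$ and $s(b_2b_3)=k+2$.

Consider two edges with a common vertex. If neither is inside a block, then (S1) and (S2) follow from the Claim, as in Lemma \ref{lem:slopes}. If both are inside a block, they hold by construction.

For the mixed case, note that the edges leaving $L$ have slopes at least $1-o(1)$, and those entering $R$ have slopes at most $9+o(1)$. The edges entering $B$ have slopes $k+o(1)$, and those leaving it have slopes $k+6+o(1)$. So, for each block, the edges entering from the left have smaller $s$ than the edges inside. These in turn have smaller $s$ than the edges leaving to the right. This gives (S1). It also gives (S2), because the required third edge is always present. Indeed, by (J2)--(J5), a vertex to the right of a block is adjacent to an initial segment of that block, and a vertex to its left is adjacent to a final segment.
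\end{proof}

\begin{eg}
Join $H^*$ and $H$ along the links $(A^*,A)$ and $(T^*,T)$. The result has $30$ vertices. It has a slope order by Lemmas \ref{lem:slopes} and \ref{lem:hub} and Proposition \ref{prop:join}(c). In a realization we would have
\[
1<r(A^*)r(T^*)<r(A)r(T)<1.
\]
So we obtain a maximal green sequence for $\Lambda_{29}$ whose set of modules is not linear.
\end{eg}

\begin{rem}\label{rem:cont}
The realizations in Lemma \ref{lem:wire}(b), Lemma \ref{lem:hub} and Proposition \ref{prop:join}(b) are given by formulas which are continuous in the data. Each small parameter is chosen so that finitely many strict inequalities between limits persist, and these limits are locally uniform in the data. So, if the data vary continuously over a compact space, the parameters can be chosen once for the whole family. The realizations then vary continuously.
\end{rem}

\section{Ratio systems and universality}\label{sec3}

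\subsection{From ratios to graphs}

A \emph{ratio system} in real unknowns $x_1<\dots<x_N$ is a finite list of inequalities of the forms
\[
r(T)\,r(T')<1\qquad\text{and}\qquad r(T)\,r(T')>1,
\]
where $T$ and $T'$ are increasing triples of unknowns.

\begin{prop}\label{prop:graph}
From a ratio system with $N$ unknowns and $m$ inequalities one can construct, in polynomial time, a graph $G$ with $N+20m$ vertices, of which $N$ are distinguished. It has the following properties.
\begin{enumerate}
\item[(a)] $G$ has a slope order.
\item[(b)] In every realization of $G$, the abscissae of the distinguished vertices solve the system.
\item[(c)] Up to an increasing affine change of coordinate, every solution arises in this way. For a continuous family of solutions over a compact space, the realizations can be chosen continuously.
\end{enumerate}
\end{prop}

\begin{proof}
Start with the path on the $N$ distinguished vertices. It is an arch, so every triple of its vertices is a cap. It is realized with arbitrary abscissae on the parabola $y=-x^2$. We add the inequalities one at a time. Let $G'$ be the graph built so far.

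For $r(T_1)r(T_2)<1$, join $G'$ on the left with a new copy of $H$ on the right, along the links $(T_1,A)$ and $(T_2,T)$. Every realization then satisfies
\[
r(T_1)r(T_2)<r(A)r(T)<1.
\]
Conversely, suppose that a realization of $G'$ has $\theta=r(T_1)r(T_2)<1$. By Lemma \ref{lem:hub} we can realize $H$ with $r(A)=\theta^{-1/4}r(T_1)$ and $r(T)=\theta^{-1/4}r(T_2)$. Proposition \ref{prop:join}(b) then realizes the join, without changing any ratio in $G'$.

For $r(T_1)r(T_2)>1$, join a new copy of $H^*$ on the left with $G'$ on the right, along $(A^*,T_1)$ and $(T^*,T_2)$. The same argument applies.

Each step adds $20$ vertices. Part (a) follows from Proposition \ref{prop:join}(c), and continuity follows from Remark \ref{rem:cont}.
\end{proof}

\subsection{From polynomials to ratios}

Let $P_j,Q_j$ be finitely many polynomials in $\xi_1,\dots,\xi_k$. Suppose that they are computed from $1,\xi_1,\dots,\xi_k$ by a program consisting of additions and multiplications. Put
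\begin{equation}\label{eq:X}
X=\{\xi\in(0,\infty)^k\,:\,P_j(\xi)>Q_j(\xi)\text{ for all }j\}.
\end{equation}
Any finite system of strict integer polynomial inequalities in positive unknowns can be written in this way. To do so, move the negative terms to the other side and add $1$ to both sides.

\begin{prop}\label{prop:arith}
One can construct, in polynomial time, a ratio system with distinguished triples $T_1,\dots,T_k$ and the following properties. Its numbers of unknowns and inequalities are at most linear in $k$, the number of inequalities in \eqref{eq:X} and the length of the program.
\begin{enumerate}
\item[(a)] Every solution satisfies $(r(T_1),\dots,r(T_k))\in X$.
\item[(b)] For every compact $C\subset X$ there is a continuous family of solutions, indexed by $\xi\in C$, with $r(T_i)=\xi_i$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
We arrange the unknowns in disjoint groups of three or four consecutive ones. The gaps within different groups can be prescribed independently.

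Call $r(T)$ and $1/r(T)$ \emph{terms}. Any strict inequality between two terms can be imposed. The inequalities $r(T)<1/r(T')$ and $1/r(T)<r(T')$ are allowed as they stand. For $r(T)<r(T')$, take a new group $U$ of three unknowns and require
\[
r(T)r(U)<1<r(T')r(U).
\]
When $r(T)<r(T')$, this is satisfied by $r(U)=(r(T)r(T'))^{-1/2}$.

In a group $z_1<z_2<z_3<z_4$, the ratios $\alpha=r(z_1,z_2,z_3)$ and $\beta=r(z_2,z_3,z_4)$ can be any positive numbers, and
\[
r(z_1,z_2,z_4)=f(\alpha,\beta),\qquad\text{where }f(\alpha,\beta)=\alpha(1+\beta).
\]
The function $f$ is increasing in both arguments. Together with inversion it generates the operations we need, since
\[
\frac1{\alpha\beta}=f\Bigl(\frac1{f(\alpha,\beta)},\frac1\beta\Bigr),\qquad
\alpha+\beta=f\Bigl(\alpha,\ \beta\cdot\frac1\alpha\Bigr),\qquad
1=\xi_1\cdot\frac1{\xi_1}.
\]
So we may rewrite the program, with linear increase in length, to use only $f$ and inversion.

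Take a group $T_i$ of three unknowns for each $i$, and put $\xi_i=r(T_i)$. To each value $g$ computed by the program we attach two terms $g^-,g^+$, in such a way that every solution satisfies
\begin{equation}\label{eq:sandwich}
g^-\le g(\xi)\le g^+.
\end{equation}
For an input put $\xi_i^\pm=r(T_i)$. For an inverse put $(1/g)^\pm=1/g^\mp$. For $h=f(g_1,g_2)$ take two new groups of four unknowns, with ratios $\alpha^+,\beta^+$ and $\alpha^-,\beta^-$. Require
\[
\alpha^+>g_1^+,\qquad\beta^+>g_2^+,\qquad\alpha^-<g_1^-,\qquad\beta^-<g_2^-,
\]
and let $h^\pm$ be the term $f(\alpha^\pm,\beta^\pm)$. Then \eqref{eq:sandwich} holds by induction. Finally require $P_j^->Q_j^+$ for all $j$. This gives (a).

For (b), fix $\lambda>1$. Choose successively $\alpha^\pm=\lambda^{\pm1}g_1^\pm$ and $\beta^\pm=\lambda^{\pm1}g_2^\pm$. All terms are continuous in $(\xi,\lambda)$, and $g^\pm\to g(\xi)$ uniformly on $C$ as $\lambda\to1$. So a single $\lambda$ close to $1$ gives $P_j^->Q_j^+$ on all of $C$.
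\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

Given $X$ as in \eqref{eq:X}, let $G_X$ be the graph obtained from Propositions \ref{prop:arith} and \ref{prop:graph}. By Proposition \ref{prop:mgs}, the set $\cS(G_X)$ is the set of modules of a maximal green sequence, which we can compute in polynomial time. By Proposition \ref{prop:dict}, there is a continuous map
\[
\pi=(r(T_1),\dots,r(T_k)):\ \text{chamber of }\cS(G_X)\longrightarrow X.
\]
It has a continuous section over every compact subset of $X$. In particular,
\begin{equation}\label{eq:main}
\cS(G_X)\text{ is linear}\iff G_X\text{ has a realization}\iff X\ne\emptyset.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmA}]
The problem is in $\ER$, since stability of $M_{ij}$ is a Boolean combination of quadratic inequalities in $(a,b)$.

For hardness we use the theorem of Mn\"ev and Shor \cite{Mnev}, \cite{Shor}; see also \cite{Mat}. It says that it is $\ER$-complete to decide whether there are points in the plane, no three collinear, with prescribed orientations of all triples. The points may be translated into the open positive quadrant, and each orientation is a strict quadratic inequality. So it is $\ER$-hard to decide whether a set \eqref{eq:X} is nonempty. Now apply \eqref{eq:main}.
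\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(a) Embed the complex as a compact polyhedron $C\subset(0,1)^k$. Let $U\subset(0,1)^k$ be an open neighborhood which retracts onto $C$. By the Weierstrass approximation theorem, there is an integer polynomial $F$ which is positive on $C$ and negative on $[0,1]^k\setminus U$. The set
\[
X=\{\xi\in(0,1)^k:F(\xi)>0\}
\]
has the form \eqref{eq:X}, and $C\subset X\subset U$. A section of $\pi$ over $C$ embeds $C$ in the chamber. Composing $\pi$ with the retraction $U\to C$ gives a left inverse.

(b) Define $X$ by $\xi_1>2$ and $\xi_{i+1}>\xi_i^2$ for $i<k$. Then $X\ne\emptyset$, and $G_X$ has $n+1=O(k)$ vertices. The perturbation in Proposition \ref{prop:dict} does not change $b$. So every $(a,b)$ with stable set $\cS(G_X)$ satisfies $r(T_k)>2^{2^{k-1}}$. This ratio is a quotient of two sums of entries of $b$. If $b$ is integral, one of its entries exceeds $2^{2^{k-1}}/n$.
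\end{proof}

\section{Algebras with only one set of green modules}\label{sec4}

Let $K$ be infinite, let $\Lambda=\Lambda_n$, and let $G$ be a graph on $\{0,\dots,n\}$ with a slope order $s$. We enlarge $\Lambda$ so as to exclude every maximal green sequence whose set of modules differs from $\cS(G)$.

Let $\Pi$ be the set of pairs $(e,f)$ of edges with a common vertex such that $s(e)<s(f)$. By (S1) and (S2) it depends only on $G$. Write $D=\Hom_K(-,K)$ and regard the $M_e$ as right modules. Define a $\Lambda$-bimodule $Y$ and a square-zero extension $\Gamma$ by
\[
Y=\bigoplus_{(e,f)\in\Pi}DM_f\otimes_KM_e,\qquad \Gamma=\Lambda\ltimes(Y\oplus Y).
\]
The algebra $\Gamma$ has $n$ simple modules. Its structure constants can be written down in time polynomial in $n$. A $\Gamma$-module is a $\Lambda$-module $N$ with two $\Lambda$-linear maps
\[
\varphi_1,\varphi_2:\ N\otimes_\Lambda Y=\bigoplus_{(e,f)\in\Pi}D\Hom_\Lambda(N,M_f)\otimes_KM_e\longrightarrow N
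\]
whose composites vanish. We identify $\Lambda$-modules with the $\Gamma$-modules on which $\varphi_1=\varphi_2=0$.

\begin{lem}\label{lem:lift}
For every injective slope order $s$ on $G$, the modules $M_e$, listed in increasing order of $s$, form a maximal green sequence for $\Gamma$.
\end{lem}

\begin{proof}
Let $N$ be a $\Gamma$-module. By Proposition \ref{prop:mgs} it has an HN-filtration as a $\Lambda$-module. Let $N_{\le t}$ and $N_{<t}$ be the terms formed by the factors $M_e$ with $s(e)\le t$ and $s(e)<t$.

If $\Hom_\Lambda(N_{\le t},M_f)\ne0$, then $s(f)\le t$. So $N_{\le t}\otimes_\Lambda Y$ is a sum of modules $M_e$ with $s(e)<t$. These have no nonzero maps to $N/N_{<t}$. Hence $\varphi_1,\varphi_2$ send $N_{\le t}\otimes_\Lambda Y$ into $N_{<t}$. So the filtration consists of $\Gamma$-submodules, and its subquotients are $\Lambda$-modules. Uniqueness holds because it holds over $\Lambda$. Thus the $M_e$ form a finite HN-system for $\Gamma$.
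\end{proof}

\begin{lem}\label{lem:unique}
Every maximal green sequence for $\Gamma$ has $\cS(G)$ as its set of modules.
\end{lem}

\begin{proof}
Let $N_1,\dots,N_m$ be such a sequence. Those $N_i$ which are $\Lambda$-modules form an HN-system for $\Lambda$, since the HN-factors of a $\Lambda$-module are $\Lambda$-modules.
\vskip.2cm

\underline{Claim}: If $(e,f)\in\Pi$, then no HN-factor of $M_e$ comes later than any HN-factor of $M_f$.
\vskip.2cm

Proof: For $c\in K$ define a $\Gamma$-module $E_c=M_f\oplus M_e$ as follows. The map $\varphi_1$ is the evaluation map
\[
M_f\otimes_\Lambda DM_f\otimes_KM_e\to M_e
\]
on the summand indexed by $(e,f)$, and is zero elsewhere. The map $\varphi_2$ is $c\varphi_1$. Every subquotient of $E_c$ satisfies $\varphi_2=c\varphi_1$. So an $N_i$ which is not a $\Lambda$-module is a subquotient of $E_c$ for at most one $c$.

Since $K$ is infinite, there is a $c$ for which all HN-factors of $E_c$ are $\Lambda$-modules. The HN-filtration of $E_c$ is then the direct sum of those of $M_f$ and $M_e$. But a $\Gamma$-submodule which contains a nonzero element of $M_f$ contains all of $M_e$. The Claim follows.
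\vskip.2cm

We show by induction on $k-i$ that $M_{ik}$ occurs in the sequence if and only if $ik$ is an edge.

Suppose that $ik$ is an edge and $M_{ik}$ does not occur. Then $M_{ik}$ has at least two HN-factors. The last of them is a quotient $M_{ij}$ with $j<k$, and $ij$ is an edge by induction. By (S1) we have $(ij,ik)\in\Pi$. So the Claim says that $M_{ij}$ comes no later than the first factor of $M_{ik}$, a contradiction.

Suppose that $ik$ is not an edge, and take an arch from $i$ to $k$. By induction the modules of its edges occur in the sequence. By (S2) and the Claim, their positions decrease along the arch. So they are the HN-factors of $M_{ik}$. There are at least two of them, so $M_{ik}$ does not occur.

By the Claim, position in the sequence is now a slope order on $G$. By Lemma \ref{lem:lift} the $M_e$ already form a maximal green sequence for $\Gamma$. So there are no other $N_i$.
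\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemmas \ref{lem:lift} and \ref{lem:unique}, the algebra $\Gamma$ has maximal green sequences, and all of them consist of $\cS(G)$. Taking $G=G_X$ and using \eqref{eq:main}, it suffices to show that $\cS(G)$ is linear for $\Gamma$ if and only if it is linear for $\Lambda$.

A $\Lambda$-module has the same submodules over both algebras. So linearity for $\Gamma$ implies linearity for $\Lambda$. Conversely, take a realization of $G$ and perturb it so that the slopes of its edges are distinct. These slopes form a slope order. By the proof of Lemma \ref{lem:lift}, every $\Gamma$-module has a filtration whose subquotients are $\Lambda$-modules of strictly increasing slope. For a stable module this filtration has only one step. So the stable $\Gamma$-modules are exactly the stable $\Lambda$-modules.
\end{proof}

\section{Proof of Theorem \ref{thmD}}\label{sec5}

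Two vertices of a simple polygon are adjacent in its \emph{visibility graph} if they are consecutive on the boundary, or if the open segment between them lies in the interior. In this section the input graphs carry no order unless one is specified.

All the problems in Theorem \ref{thmD} belong to $\ER$. One guesses the order of the vertices, and the remaining conditions are Boolean combinations of sign conditions on determinants.

For terrains with prescribed order, hardness follows from \eqref{eq:main} and Proposition \ref{prop:dict}. To treat the other cases, let $G=G_X$ have vertices $0,\dots,n$. Since $G$ is a join, $0$ and $n$ are adjacent. Form a graph $\widehat G$ by adding vertices $w_0,\dots,w_{n+1}$, where
\begin{itemize}
\item $w_i$ is adjacent only to $i-1$ and $i$, for $1\le i\le n$;
\item $w_0$ is adjacent only to $0$, and $w_{n+1}$ only to $n$.
\end{itemize}
Form $\widehat G^+$ by adding one more vertex $z$, adjacent to all the others.

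A Hamiltonian path in $\widehat G$ must end at $w_0$ and $w_{n+1}$, and must use both edges at every other $w_i$. So, up to reversal, the only Hamiltonian path is
\begin{equation}\label{eq:path}
w_0,\ 0,\ w_1,\ 1,\ \dots,\ w_n,\ n,\ w_{n+1}.
\end{equation}
A Hamiltonian cycle in $\widehat G^+$ becomes a Hamiltonian path in $\widehat G$ when $z$ is removed. So this cycle is also unique. It therefore makes no difference whether the boundary order is prescribed. By \eqref{eq:main}, Theorem \ref{thmD} follows from the next lemma.

\begin{lem}
The following are equivalent.
\begin{enumerate}
\item $G$ has a realization.
\item $\widehat G$ is the visibility graph of a terrain.
\item $\widehat G^+$ is the visibility graph of a simple polygon.
\end{enumerate}
\end{lem}

\begin{proof}
$(1)\Rightarrow(2),(3)$. Add the points $w_i$ to a realization of $G$, with abscissae in the order \eqref{eq:path} and a common, very negative ordinate. Each of them sees only its neighbors in that order. Visibility among the old points does not change. This gives (2).

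Now place $z$ very high, with abscissa between those of $w_0$ and $w_{n+1}$. Join it to these two points. If $z$ is high enough, the result is a simple polygon and $z$ sees all of its vertices. The two new sides then meet no segment between vertices of the terrain except at $w_0$ and $w_{n+1}$. This gives (3).

$(2)\Rightarrow(1)$. After a reflection, the vertices are in the order \eqref{eq:path}. Deleting $w_0$ and $w_{n+1}$ does not affect visibility among the others. For $1\le i\le n$, the point $w_i$ is strictly below the segment from $i-1$ to $i$, because these two vertices are adjacent. Suppose that $w_i$ lies on or above the segment between two vertices of $G$ on opposite sides of it. Then $i-1$ or $i$ lies strictly above that segment and blocks it. So deleting the $w_i$ leaves a terrain with visibility graph $G$. Now use Proposition \ref{prop:dict}.

$(3)\Rightarrow(1)$. The boundary of the polygon is the path \eqref{eq:path}, closed up by $z$. Since $z$ sees all vertices, the diagonals from $z$ triangulate the polygon. So the rays from $z$ to the vertices in \eqref{eq:path} turn strictly monotonically, through a total angle less than $2\pi$. The open segment from $0$ to $n$ lies in the interior of the polygon. Hence the angle swept out from the ray through $0$ to the ray through $n$ is less than $\pi$.

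Cut off the two triangles containing $w_0$ and $w_{n+1}$. What remains is the part of the polygon in a convex sector, so visibility among its vertices is unchanged. Choose coordinates in which $z$ is the origin and the rest of this part lies in the half-plane $y<0$. Apply the projective map
\[
(x,y)\mapsto(-x/y,\ -1/y).
\]
It preserves segments in that half-plane. It takes rays from $z$ to vertical lines, and sends $z$ to infinity in the upward direction. So it carries the remaining polygon to the region above a terrain. The visibility graph of this terrain is $\widehat G$ with $w_0$ and $w_{n+1}$ deleted. We conclude as in the proof of $(2)\Rightarrow(1)$.
\end{proof}

\end{document}
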